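# The Meissner Effect in Lattice BCS Theory

Claude

*Autonomous unpublished manuscript*

### Global Minimizers of the Free Energy and the London Penetration Depth

**Abstract.** We prove that a lattice BCS superconductor in equilibrium expels a weak magnetic field. The electrons have an on-site attraction of arbitrary strength and a small fixed charge, and the magnetic field is determined self-consistently. At every temperature below the critical one, zero included, the free energy has a unique global minimizer up to gauge, and its magnetic field decays exponentially away from the surface. The admissible applied field and the decay length do not depend on the size of the sample. The result covers planar samples without holes and three-dimensional balls, both surrounded by vacuum. At and above the critical temperature the field penetrates. The proof combines the clustering of thermal fermions with an exact identity for the free energy, which produces a mass term in the semiclassical Maxwell equation and also controls configurations with vortices.

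## 1 Introduction

A superconductor differs from a perfect conductor by a property of its equilibrium states. In an applied field below a critical value, the state of lowest free energy carries no magnetic field outside a surface layer. This is the Meissner effect. To derive it, one has to show that the field is screened by the current it induces. One also has to show that the screened state has lower free energy than all states with vortices or normal regions, for fields that do not shrink as the sample grows.

Bardeen, Cooper and Schrieffer [BCS57] obtained screening by linear response around the homogeneous state, and gauge invariance was clarified in [And58, Nam60]. The rigorous theory of their functional includes the lattice model [BLS94], the translation invariant continuum model [HHSS08], and the derivation of Ginzburg–Landau theory near the critical temperature [FHSS12, DHM23]. In these works the magnetic field is absent or prescribed, so it cannot be expelled.

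Chenn and Sigal [CS21] do include a self-consistent field, and construct normal, superconducting and vortex lattice solutions. Sewell [Sew90] excludes uniform fields assuming off-diagonal long-range order. Bru and de Siqueira Pedra [BP13] prove a macroscopic form of the effect in a strong coupling model. A theory of the Meissner state as a global minimizer exists for the phenomenological Ginzburg–Landau functional [SS07]. We know of no such theorem for a BCS functional.

Our starting point is the work of Galanda [Gal24] on thermal Dirac fields, from which we take two ideas. First, the Fermi factor is regular at zero energy, so thermal fermions cluster even without a mass. Second, when the equilibrium current is inserted in the semiclassical Maxwell equation, its response kernel acts as a mass for the field. In [Gal24] this gives Debye screening at first order, while the magnetic mass vanishes. Here we show that pairing makes the magnetic mass positive, and we solve the full nonlinear problem.

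Let $\Delta$ be the pairing field, $B$ the magnetic field and $\beta_c$ the BCS critical inverse temperature. Let $\kappa$ be the coefficient of the field energy, which is proportional to the inverse square of the charge. The definitions are in Section 2.

**Theorem 1.1.** *Let $d\in\{2,3\}$, $g>0$, $|\mu|<2d$ and $\beta_c<\beta_1<\infty$. There are $\ell,\delta,\kappa_0,\lambda_0>0$, and for each $\kappa\ge\kappa_0$ there are $H_*,C_\kappa>0$, such that the following holds for all $\beta\in[\beta_1,\infty]$.*

*If $d=2$, let $\Lambda$ be any finite connected union of $\ell$-cubes without holes. If $d=3$, let $\Lambda$ be a lattice ball of any radius $R\ge4\ell$. For every uniform applied field with $|H|\le H_*$, the free energy $\mathcal G^{\rm vac}_H$ has exactly one minimizer up to gauge. It satisfies $|\Delta|\ge\delta/2$ and, for every plaquette $p$ of the sample,*
$$|B_p|\le C_\kappa|H|\,e^{-\operatorname{dist}(p,\mathbb Z^d\setminus\Lambda)/\lambda},\qquad\lambda=\lambda_0\sqrt\kappa .$$

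Theorem 4.2 treats general shapes and non-uniform applied fields when only the field energy inside the sample is counted. The range of temperatures is optimal, as the next statement shows. In it, $\partial\Lambda$ is the set of sites of $\Lambda$ with a neighbour outside.

**Proposition 1.2.** *Let $0<\beta\le\beta_c$. There is $C$ such that, for $\kappa\ge C$, for the same samples and every uniform $H$, every minimizer of $\mathcal G_H^{\rm vac}$ satisfies*
$$\sum_{p\subset\Lambda}(B_p-H_p)^2\le C\kappa^{-1}\big(|H|^2|\Lambda|+|\partial\Lambda|\big).$$

These results concern the mean-field lattice model. We do not treat the many-body Hamiltonian or continuum pair potentials. Some lower bound on $\kappa$ is to be expected, since lattice fermions can gain energy by creating flux [Lie94].

The main new tool is the identity (3.3). For a constant reference gap it reduces to concavity in the square of the Hamiltonian, which was used in [BLS94]. Our version allows the non-constant gap that a boundary produces. We also use the Combes–Thomas method [CT73], local gauges as in magnetic perturbation theory [Nen02], and a compactness argument in the style of [AL87]. An electrostatic counterpart of our fixed point argument is due to Levitt [Lev20].

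Section 2 introduces the model and the clustering estimates. Section 3 constructs the state without applied field and proves its global stability. Section 4 solves the Maxwell equation and identifies the minimizer. Section 5 adds the surrounding vacuum. The longer estimates are in the appendices.

## 2 BCS Theory with a Classical Magnetic Field

### 2.1 Samples and Free Energy

For finite $\Lambda\subset\mathbb Z^d$, let $\Lambda_1$ and $\Lambda_2$ be the oriented bonds and plaquettes with all vertices in $\Lambda$. Distances are Euclidean distances between centres. An $\ell$-cube is a lattice translate of $\{1,\dots,\ell\}^d$, with $\ell\ge2$. We write $\|\cdot\|_p$ for $\ell^p$ and Schatten norms, and a bar for entrywise conjugation.

**Definition 2.1.** An $(\ell,K)$**-sample** is a finite connected union $\Lambda$ of $\ell$-cubes with the following property. Every closed path in $\Lambda$ of length $s$ through a site $x$ bounds an integer combination of plaquettes of $\Lambda_2$. These lie within distance $Ks$ of $x$, and their coefficients have modulus at most $Ks$.

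A planar set has *no holes* if it contains every site enclosed by one of its cycles. Winding numbers then give the required combination with $K=3$.

The *lattice ball* $\Lambda_R$ is the union of the $\ell$-cubes contained in $\{|x|\le R\}$. It is monotone: if $x\in\Lambda_R$ and $|y_i|\le|x_i|$ for all $i$, then $y\in\Lambda_R$. A closed path can therefore be contracted, one coordinate at a time, to the point of its bounding box nearest to the origin. Again $K=3$ works.

A configuration consists of a real vector potential $A_{xy}=-A_{yx}$ on bonds and a function $\Delta:\Lambda\to\mathbb C$. The field $B=\operatorname{curl}A$ is the circulation of $A$ around plaquettes. Put
$$(h_Af)(x)=-\sum_{y\in\Lambda,\ |y-x|=1}e^{iA_{xy}}f(y)-\mu f(x),\qquad\mathcal D(A,\Delta)=\begin{pmatrix}h_A&\Delta\\ \bar\Delta&-\bar h_A\end{pmatrix}.$$
Let $\phi_\beta(E)=\beta^{-1}\log\cosh(\beta E/2)$ and $\phi_\infty(E)=|E|/2$.

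**Definition 2.2.** The **BCS free energy** is
$$\mathcal F(A,\Delta)=g^{-1}\|\Delta\|_2^2-T(A,\Delta),\qquad T=\operatorname{Tr}\phi_\beta(\mathcal D).$$
For an applied field $H$, which is a real function on plaquettes, we set
$$\mathcal G_H=\mathcal F+\frac\kappa2\sum_{p\in\Lambda_2}(B_p-H_p)^2,\qquad\mathcal G^{\rm vac}_H=\mathcal F+\frac\kappa2\sum_{p\subset\mathbb Z^d}(B_p-H_p)^2 .$$
In the second functional $A$ is defined on all bonds of $\mathbb Z^d$.

The usual BCS functional of a matrix $0\le\Gamma\le1$ is
$$\operatorname{Tr}\mathcal D(A,0)\Gamma+\beta^{-1}\operatorname{Tr}\big[\Gamma\log\Gamma+(1-\Gamma)\log(1-\Gamma)\big]-g\sum_x|\Gamma_{12}(x,x)|^2 .$$
Writing $-g|\alpha|^2=\min_\Delta(|\Delta|^2/g+2\operatorname{Re}\bar\Delta\alpha)$ and minimizing over $\Gamma$ gives $\mathcal F$, up to a constant. The two minimization problems are thus equivalent.

The functionals in Definition 2.2 are invariant under the gauge transformations
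$$A_{xy}\mapsto A_{xy}+\theta_x-\theta_y,\qquad\Delta_x\mapsto e^{2i\theta_x}\Delta_x .$$
On a sample, a potential with zero curl is a pure gauge.

With $\xi_k=-2\sum_i\cos k_i-\mu$, let
$$I(\beta)=\int_{[-\pi,\pi]^d}\frac{dk}{(2\pi)^d}\frac{\tanh(\beta\xi_k/2)}{2\xi_k}.$$
For $|\mu|<2d$ this increases strictly from $0$ to $\infty$. The **critical inverse temperature** is defined by $I(\beta_c)=1/g$.

We use the following inequality for the ordered eigenvalues of Hermitian matrices [Bha97]:
$$\|\operatorname{eig}X-\operatorname{eig}Y\|_p\le\|X-Y\|_p,\qquad p=1,2,\infty.\tag{2.1}$$

**Remark 2.1.** By (2.1), $T$ is $1$-Lipschitz in each $\Delta_x$. Reducing a value $|\Delta_x|>g/2$ to $g/2$ therefore strictly lowers $\mathcal F$. When minimizing, we may assume $\|\Delta\|_\infty\le g/2$.

### 2.2 Matsubara Frequencies and Clustering

Fix $\beta_1>0$ and let $\beta\in[\beta_1,\infty]$. Constants $c,C>0$ may depend on $d,g,\mu,K,\beta_1$, and in this subsection on a parameter $\eta>0$. They never depend on $\Lambda$ or $\beta$. Constants $c_\kappa,C_\kappa$ may also depend on $\kappa$.

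Let $\mathfrak m$ be the measure with mass $1/\beta$ at each odd multiple of $\omega_0=\pi/\beta$. For $\beta=\infty$ let $d\mathfrak m=d\omega/2\pi$ and $\omega_0=0$. The product formula for $\cosh$ gives
$$\phi_\beta(E)=\int\log\Big|1+\frac E{i\omega}\Big|\,d\mathfrak m=:\chi_\beta(E^2),\qquad2\chi_\beta'(E^2)=\int\frac{d\mathfrak m}{E^2+\omega^2}=\frac{\tanh(\beta E/2)}{2E}.\tag{2.2}$$
For decreasing $f\ge0$ and $t>0$ we have
$$\int_{|\omega|\ge t}f(|\omega|)\,d\mathfrak m\ge\frac1\pi\int_{t+2\pi/\beta}^\infty f(\omega)\,d\omega.\tag{2.3}$$

For real $\Delta$ we introduce the auxiliary operator
$$\tilde{\mathcal D}(A,\Delta)=h_A\sigma_3+\Delta\sigma_1,\qquad\tilde T=\operatorname{Tr}\phi_\beta(\tilde{\mathcal D}),$$
where the $\sigma_i$ are Pauli matrices. It equals $\mathcal D$ when $A$ takes values in $\pi\mathbb Z$. Evaluating $\sigma_1\tilde{\mathcal D}+\tilde{\mathcal D}\sigma_1=2\Delta$ on an eigenvector gives
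$$|\tilde{\mathcal D}(A,\Delta)|\ge\min_x\Delta_x\quad\text{for every }A.\tag{2.4}$$

Let $\Lambda(x,n)$ be the ball of radius $n$ about $x$ in the graph $\Lambda$, together with its bonds. In the next statement the lowest frequency $\omega_0$ and a spectral gap play the same role.

**Proposition 2.1.** *There are smooth gauge invariant functions $\tau_{x,n}$, depending only on the variables in $\Lambda(x,n)$, with the following property. Suppose that $\Delta$ is real, $\|\Delta\|_\infty\le g+1$ and $\mathcal D^2+\omega_0^2\ge\eta^2$. Then*
$$T=\mathrm{const}+\sum_{x\in\Lambda}\sum_{n\ge1}\tau_{x,n},$$
*the series can be differentiated term by term, and the partial derivatives of $\tau_{x,n}$ of order at most three are bounded by $Ce^{-cn}$.*

*The same holds for $\tilde{\mathcal D}$ and $\tilde T$. The corresponding functions $\tilde\tau_{x,n}$ are even in $A$ and invariant under gauge transformations of $A$ at fixed $\Delta$.*

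**Proposition 2.2.** *Let $\Lambda$ be an $(\ell,K)$-sample. Suppose either that $\eta\le\Delta\le g$, or that $\Delta=0$ and $\omega_0\ge\eta$. Then, for every $A$,*
$$|\tilde T(A,\Delta)-\tilde T(0,\Delta)|+\sum_y|\partial_{\Delta_y}\tilde T(A,\Delta)-\partial_{\Delta_y}\tilde T(0,\Delta)|\le C\|B\|_2^2 .$$
*In the second case we also have*
$$\sum_x|2\chi_\beta'(h_A^2)(x,x)-I(\beta)|\le C(\|B\|_2^2+|\partial\Lambda|).$$

Both propositions are proved in Appendix A.

## 3 Equilibrium States without Applied Field

From now on $\beta_1>\beta_c$, except in Section 5.2. We first construct a solution of the gap equation that stays positive up to the boundary.

**Proposition 3.1.** *There are $\ell$ and $0<\delta\le\min(1,g/2)$ such that every $(\ell,K)$-sample carries a function $\Delta^0$ with*
$$\delta\le\Delta^0\le g/2,\qquad\partial_{\Delta_x}\tilde T(0,\Delta^0)=2\Delta^0_x/g\quad\text{for all }x.\tag{3.1}$$

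*Proof.* For $0<\varepsilon<g/2$, let $\Delta$ minimize $\mathcal F(0,\cdot)$ on $[\varepsilon,\infty)^\Lambda$. By Remark 2.1, $\Delta\le g/2$. By (2.4), $\mathcal F$ is differentiable there, also when $\beta=\infty$. It suffices to prove $\Delta\ge\delta$ with $\delta$ independent of $\varepsilon$, because the constraint is then inactive for $\varepsilon<\delta$.

Put $G_\omega=(\mathcal D(0,\Delta)+i\omega)^{-1}$. The identity $\sigma_1G_\omega+G_\omega^*\sigma_1=2G_\omega^*\Delta G_\omega$ and (2.2) give
$$\partial_{\Delta_x}\tilde T=2\sum_y\Pi(x,y)\Delta_y,\qquad\Pi(x,y)=\frac12\int\|G_\omega(y,x)\|_2^2\,d\mathfrak m .$$
The kernel $\Pi$ is nonnegative and symmetric. Minimality implies
$$\sum_y\Pi(x,y)\Delta_y\le\Delta_x/g.\tag{3.2}$$

For neighbours $x,y$ we have $G_\omega(y,x)=-\omega^{-2}\sigma_3+O(|\omega|^{-3})$. Thus $\Pi(x,y)\ge c$ by (2.3), and (3.2) gives $\Delta_x\ge c\Delta_y$. It remains to bound $\max_{\Lambda'}\Delta$ from below on each $\ell$-cube $\Lambda'\subset\Lambda$.

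Since $2\le\Delta_x/\Delta_y+\Delta_y/\Delta_x$, inequality (3.2) yields
$$\frac1{2|\Lambda'|}\int\|1_{\Lambda'}G_\omega1_{\Lambda'}\|_2^2\,d\mathfrak m=\frac1{|\Lambda'|}\sum_{x,y\in\Lambda'}\Pi(x,y)\le\frac1g .$$
We compare with the normal state. Let $\mathcal D^0$ be the operator on all of $\mathbb Z^d$ with $A=\Delta=0$, and let $G^0_\omega$ be its resolvent. Then
$$\|G_\omega^01_{\Lambda'}\|_2^2=2|\Lambda'|\,\iota(\omega),\qquad\iota(\omega)=\int\frac{dk}{(2\pi)^d}\frac1{\xi_k^2+\omega^2}\le\omega^{-2}.$$
Moreover $G^0_\omega1_{\Lambda'}-1_{\Lambda'}G_\omega=G^0_\omega WG_\omega$, where $W=1_{\Lambda'}\mathcal D-\mathcal D^01_{\Lambda'}$. The matrix $W$ contains only the values of $\Delta$ in $\Lambda'$ and the bonds leaving $\Lambda'$. Hence
$$\frac{\|1_{\Lambda'}G_\omega1_{\Lambda'}\|_2^2}{2|\Lambda'|}\ge\iota(\omega)-C|\omega|^{-3}\Big(\ell^{-1/2}+\max_{\Lambda'}\Delta\Big).$$

As $I(\infty)=\infty$, we can fix $\omega_1>0$ with $\pi^{-1}\int_{3\omega_1}^\infty\iota\ge I(\beta_1)$. Then $\int_{|\omega|\ge\omega_1}\iota\,d\mathfrak m\ge I(\beta_1)$ for all $\beta\ge\beta_1$. Indeed, this integral equals $I(\beta)$ if $\pi/\beta\ge\omega_1$, and otherwise (2.3) applies. Also $\int_{|\omega|\ge\omega_1}|\omega|^{-3}d\mathfrak m\le C$. Integrating, we obtain
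$$0<I(\beta_1)-1/g\le C\Big(\ell^{-1/2}+\max_{\Lambda'}\Delta\Big).$$
Here $C$ does not depend on $\ell$, so a large fixed $\ell$ gives the required bound. ∎

We fix this $\ell$, a sample $\Lambda$ and the function $\Delta^0$. The next theorem bounds the free energy from below by a Ginzburg–Landau energy. It has no boundary error and needs no smallness of the configuration.

**Theorem 3.2.** *Let $\|\Delta\|_\infty\le g$ and $\psi=\Delta/\Delta^0$. For every $A$,*
$$\mathcal F(A,\Delta)-\mathcal F(0,\Delta^0)\ge c\sum_x(|\psi_x|^2-1)^2+c\sum_{xy\in\Lambda_1}|\psi_x-e^{2iA_{xy}}\psi_y|^2-C_0\|B\|_2^2 .$$

*Proof.* For $\omega\ne0$ define
$$t=(\Delta^0)^{-1/2}h_A(\Delta^0)^{-1/2},\qquad m=t+i\omega/\Delta^0,$$
$$P=(1+mm^*)^{-1},\qquad Q=(1+m^*m)^{-1}.$$
The matrices $P$ and $Q$ have the same eigenvalues and are exchanged by $\omega\mapsto-\omega$. Multiplying $\mathcal D(A,\Delta)+i\omega$ and $\tilde{\mathcal D}(A,\Delta^0)+i\omega$ on both sides by $(\Delta^0)^{-1/2}$ gives
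$$N=\begin{pmatrix}m&\psi\\ \bar\psi&-\bar m\end{pmatrix},\qquad\tilde N=\begin{pmatrix}m&1\\1&-m^*\end{pmatrix}.$$
We have $\tilde N\tilde N^*=\operatorname{diag}(P^{-1},Q^{-1})$. So $|\det\tilde N|=1/\det P$, and the off-diagonal blocks of $\tilde N^{-1}$ are $Q$ and $P$. By (2.2),
$$\rho_x(A):=\int P(x,x)\,d\mathfrak m=\tfrac12\Delta_x^0\,\partial_{\Delta_x}\tilde T(A,\Delta^0).$$
In particular $\rho_x(0)=(\Delta_x^0)^2/g$ by (3.1).

Consider the positive definite matrix $Y=N^*\operatorname{diag}(P,\bar P)N$. Its blocks are
$$Y_{11}=\bar Y_{22}=1-Q+\psi\bar P\bar\psi,\qquad Y_{12}=Qm^*\psi-\psi\bar m\bar Q .$$
Consequently
$$\tfrac12\log\det Y=\log|\det N|-\log|\det\tilde N|,\qquad\tfrac12\operatorname{Tr}(Y-1)=\sum_x(|\psi_x|^2-1)P(x,x).$$
Integrating in $\omega$ and using (2.2), we arrive at the identity
$$\begin{aligned}\mathcal F(A,\Delta)-\mathcal F(0,\Delta^0)={}&\frac12\int\operatorname{Tr}(Y-1-\log Y)\,d\mathfrak m\\&+\tilde T(0,\Delta^0)-\tilde T(A,\Delta^0)+\sum_x(|\psi_x|^2-1)\big(\rho_x(0)-\rho_x(A)\big).\end{aligned}\tag{3.3}$$
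Since $|\psi|\le g/\delta$, Proposition 2.2 bounds the second line from below by $-C_0\|B\|_2^2$.

We turn to the first line. From $\|P^{1/2}m\|\le1$ and $P\le1$ we get $Y\le C$. Therefore $\operatorname{Tr}(Y-1-\log Y)\ge c\|Y-1\|_2^2$. We also have $P,Q\ge c(1+\omega^2)^{-1}$.

The entries $(Y_{11}-1)(x,x)$ at $\omega$ and at $-\omega$ add up to $(|\psi_x|^2-1)(P+Q)(x,x)$. With (2.3), this gives the first term of the claim.

For the second term, put $X=t\psi-\psi\bar t$. Both $m^*\psi-\psi\bar m$ and $m\psi-\psi m^T$ are equal to $X$. Thus
$$Q^{-1}Y_{12}\bar Q^{-1}=m^*\psi(1+m^T\bar m)-(1+m^*m)\psi\bar m=X-m^*X\bar m .$$
For $|\omega|\ge g$ we have $\|m^{-1}\|\le1/2$, so the right side has Hilbert–Schmidt norm at least $3\|X\|_2$. Hence $\|Y_{12}\|_2\ge c(1+\omega^2)^{-2}\|X\|_2$. On a bond,
$$|X(x,y)|=(\Delta^0_x\Delta^0_y)^{-1/2}|\psi_x-e^{2iA_{xy}}\psi_y| .$$
Another application of (2.3) finishes the proof. ∎

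Pairs have charge two, so the gradient term sees $A$ only modulo $\pi$. For an integer-valued bond function $\nu$ and $w=(a,r)\in\mathbb R^{\Lambda_1}\times\mathbb R^\Lambda$, we therefore set
$$E_\nu(w)=\mathcal F(\pi\nu+a,\Delta^0+r).$$
The integer field $q=\operatorname{curl}\nu$ describes vortices. We call $w$ **reduced** if $|a|\le\pi/2$ and $-\delta/2\le\Delta^0+r\le g$.

**Proposition 3.3.** *There is $c_1>0$ such that, for $\kappa\ge\kappa_0:=\max(1,4C_0)$, every $\nu$ and every reduced $w$,*
$$E_\nu(w)-E_0(0)+\frac\kappa2\|\operatorname{curl}a+\pi q\|_2^2\ge c_1\big(\|w\|_2^2+\|q\|_1\big).$$

*Proof.* Apply Theorem 3.2, which leaves a term of at least $\|B\|_2^2/4$. Here $\psi\ge-1/2$, so $|\psi^2-1|\ge|\psi-1|/2$, and this controls $r$. Next,
$$|a_{xy}|\le|1-e^{2ia_{xy}}|\le|\psi_x-e^{2ia_{xy}}\psi_y|+|\psi_x-1|+|\psi_y-1| .$$
Finally $q$ is integer, so $\|q\|_1\le\|q\|_2^2\le C(\|B\|_2^2+\|a\|_2^2)$. ∎

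## 4 Linear Response and London Penetration Depth

Let $\kappa\ge\kappa_0$. We identify a bond function $J$ with $(J,0)$. In the variables $v=(a,r)$, the critical point equation of $\mathcal G_H$ is
$$E_0'(v)+\kappa\operatorname{curl}^*\operatorname{curl}a=\kappa J,\qquad J=\operatorname{curl}^*H.\tag{4.1}$$
Its site components form the gap equation. Its bond components form the semiclassical Maxwell equation, with external current $J$ and equilibrium current $-\partial_A\mathcal F$.

Proposition 3.3 with $\nu=0$ implies $E_0'(0)=0$ and
$$\mathcal L:=E_0''(0)+\kappa\operatorname{curl}^*\operatorname{curl}\ \ge\ 2c_1.\tag{4.2}$$
This is the magnetic counterpart of a positive Debye mass. We set $\varepsilon_0=\delta/(8d+4)$ and $\mathcal N(v)=E_0'(v)-E_0''(0)v$.

**Proposition 4.1.** *There is $\lambda_0$ such that, with $\lambda=\lambda_0\sqrt\kappa$, the following holds. For every bond function with $\|J\|_\infty\le c_\kappa$, the equation $\mathcal Lv+\mathcal N(v)=\kappa J$ has a solution $v[J]$ with $\|v[J]\|_\infty\le\varepsilon_0$. It is $C_\kappa$-Lipschitz in $J$ in the supremum norm, and at every site or bond $i$*
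$$|v[J]_i|\le C_\kappa\max_be^{-|i-b|/\lambda}|J_b|.\tag{4.3}$$

*Proof.* A perturbation with $\|v\|_\infty\le\varepsilon_0$ changes $\mathcal D$ by at most $(2d+1)\varepsilon_0=\delta/4$ in norm. By (2.4), Proposition 2.1 applies with $\eta=\delta/2$. After summing over $x$ and $n$, the second and third partial derivatives of $E_0$ decay exponentially in the diameter of their set of indices. Thus $|\mathcal L_{ij}|\le C\kappa e^{-c|i-j|}$ and
$$|\mathcal N_i(v)-\mathcal N_i(v')|\le C(\|v\|_\infty+\|v'\|_\infty)\sum_je^{-c|i-j|}|v_j-v_j'|.\tag{4.4}$$

Fix an index $j_0$ and let $f_i=s|i-j_0|$, with $s$ small. The symmetric part of $e^f\mathcal Le^{-f}$ has entries $\mathcal L_{ij}\cosh(f_i-f_j)$. By (4.2) and Schur's test it is at least $2c_1-C\kappa s^2$. Taking $s=2/\lambda$ with $\lambda_0$ large gives
$$|(\mathcal L^{-1})_{ij}|\le c_1^{-1}e^{-2|i-j|/\lambda}.\tag{4.5}$$

By (4.4) and (4.5), the map $v\mapsto\mathcal L^{-1}(\kappa J-\mathcal N(v))$ is a contraction on a small ball of $\ell^\infty$, whose radius is independent of $\Lambda$ and $\beta$. This gives $v[J]$, its Lipschitz dependence, and $\|v[J]\|_\infty\le C_\kappa\|J\|_\infty$.

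Now use the weighted norm $\|v\|_{(i)}=\max_je^{-|i-j|/\lambda}|v_j|$. The same two estimates give
$$\|v\|_{(i)}\le C_\kappa\|J\|_{(i)}+C_\kappa\|v\|_\infty\|v\|_{(i)} .$$
For small $J$ the last term can be absorbed, which proves (4.3). ∎

**Theorem 4.2.** *There is $H_0>0$, independent of the $(\ell,K)$-sample and of $\beta\in[\beta_1,\infty]$, with the following property. Let $H:\Lambda_2\to\mathbb R$ satisfy $\|H\|_\infty\le H_0$, and put $(a^H,r^H)=v[\operatorname{curl}^*H]$. Then $(a^H,\Delta^0+r^H)$ is the unique minimizer of $\mathcal G_H$ up to gauge. In particular, every minimizer has $|\Delta|\ge\delta/2$ and*
$$|B_p|\le C_\kappa\max_be^{-|p-b|/\lambda}|(\operatorname{curl}^*H)_b| .$$

*Proof.* Write $u=(a^H,r^H)$. Take any configuration with $\|\Delta\|_\infty\le g/2$, and choose a gauge in which $\Delta\ge0$. Decompose
$$A=a^H+a+\pi\nu,\qquad\Delta=\Delta^0+r^H+r,$$
with $\nu$ integer and $|a|\le\pi/2$. Then $w=(a,r)$ is reduced. Expanding the field energy and using (4.1) for $u$, we find
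$$\begin{aligned}\mathcal G_H(A,\Delta)-\mathcal G_H(a^H,\Delta^0+r^H)={}&E_\nu(w)-E_0(0)+\frac\kappa2\|\operatorname{curl}a+\pi q\|_2^2\\&+\mathcal R+\pi\kappa\langle\operatorname{curl}a^H-H,q\rangle,\end{aligned}$$
where
$$\mathcal R=E_\nu(u+w)-E_\nu(w)-E_0(u)+E_0(0)-E_0'(u)w.\tag{4.6}$$
Lemma B.1 gives $|\mathcal R|\le C\|u\|_\infty(\|w\|_2^2+\|q\|_1)$. The last term is at most $C_\kappa\|H\|_\infty\|q\|_1$ in modulus. By Proposition 3.3, the energy difference is therefore at least
$$(c_1-C_\kappa\|H\|_\infty)(\|w\|_2^2+\|q\|_1).$$
For small $H_0$ this is positive unless $w=0$ and $q=0$. In that case $\nu$ is the gradient of an integer function. The gauge transformation that removes $\pi\nu$ then leaves $\Delta$ unchanged. The stated bounds follow from Proposition 4.1. ∎

## 5 Samples Surrounded by Vacuum

### 5.1 Below the Critical Temperature

*Proof of Theorem 1.1.* We treat the two dimensions separately.

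• **Case $d=2$.** We have $\mathcal G_H^{\rm vac}\ge\mathcal G_H$, with equality exactly when $B=H$ outside $\Lambda_2$. Every plaquette function on $\mathbb Z^2$ is a curl, and on a sample the curl determines the potential up to gauge. So every potential on $\Lambda_1$ has an extension that achieves equality, and Theorem 4.2 applies. For uniform $H$, the current $\operatorname{curl}^*H$ vanishes on every bond whose two plaquettes belong to $\Lambda_2$. This gives the decay.

• **Case $d=3$.** Now the sample distorts the outside field. We construct this field and then reduce to Theorem 4.2.

*Step 1: the exterior graph.* Call the unit cubes of the lattice *cells*, and label them by their centres $z$. Each plaquette joins two cells, so a function $\varphi$ on cells has a gradient $\nabla\varphi$ on plaquettes. We have $\operatorname{curl}^*\nabla=0$, and a plaquette function on $\mathbb Z^3$ is a curl exactly when it is divergence-free.

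A cell or plaquette is *exterior* if it has a vertex outside $\Lambda_R$. Exterior cells, joined through exterior plaquettes, form a graph $\mathbb X$. It contains the full dual lattice in $\{|z|\ge R+2\}$ and lies in $\{|z|\ge R-2\ell-1\}$.

By monotonicity, the outermost vertex of an exterior cell is outside $\Lambda_R$. Hence a step that increases some $|z_i|$ is always an edge of $\mathbb X$. Boundedly many such steps lead to $\{|z|\ge R+10\}$. It follows that the graph distance in $\mathbb X$ is at most $C$ times the Euclidean distance.

*Step 2: the exterior equation.* Functions on $\Lambda_1$ or on exterior plaquettes are extended by zero. For a field $F$ on exterior plaquettes, let $\mathcal CF=(\operatorname{curl}^*F)|_{\Lambda_1}$. For small $F$ put $(a,r)=v[-\mathcal CF]$ and
$$B^F=\operatorname{curl}a+F-\mathcal C^*a .$$
This field equals $\operatorname{curl}a$ on $\Lambda_2$ and $F$ outside. We look for a gradient $F$ on $\mathbb X$ that makes $B^F$ divergence-free. By the equation for $v$,
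$$F-\mathcal C^*a=(1+\mathcal S)F+\mathcal Q(F),$$
where
$$\mathcal S=\kappa\,\mathcal C^*\mathcal L^{-1}\mathcal C,\qquad\mathcal Q(F)=\mathcal C^*\mathcal L^{-1}\mathcal N(v[-\mathcal CF]).$$
Here $\mathcal C^*$ acts on the bond component. Both $\mathcal SF$ and $\mathcal Q(F)$ are supported in a layer of bounded width around the sphere $|z|=R$. The operator $\mathcal S$ is nonnegative, and its kernel decays exponentially by (4.5). Also $\mathcal Q(0)=0$, and $\mathcal Q$ is $C_\kappa\varepsilon$-Lipschitz in $\ell^\infty$ on $\{\|F\|_\infty\le\varepsilon\}$.

*Step 3: solution.* Let $\mathcal V$ be the $\ell^2$-closure of the gradients of finitely supported functions on $\mathbb X$. Its elements are gradients. Define
$$\|f\|_*^2=R^{-2}\|f\|_2^2+\sup_{z\in\mathbb R^3,\,s\ge1}s^{-2}\sum_{|p-z|\le s}f_p^2 .$$
For fields supported in a layer of bounded width around the sphere, $\|f\|_*\le C\|f\|_\infty$.

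We start from the classical potential of a perfectly diamagnetic ball,
$$\varphi^0(z)=(H\cdot z)\Big(1+\frac{R^3}{2|z|^3}\Big).$$
Let $F^0$ be its discrete gradient on $\mathbb X$. Its continuum gradient is tangent to the sphere, so it stays divergence-free when replaced by zero inside. The fluxes $B^0_p$ of this continuum field form a divergence-free plaquette function that vanishes on $\Lambda_2$. The difference $f^0=F^0-B^0$ is $O(|H|)$ in a surface layer and $O(|H|R^3|p|^{-4})$ elsewhere. Hence $\|f^0\|_*\le C|H|$.

With $F=F^0+k$, it suffices to find $k\in\mathcal V$ such that
$$(1+\mathcal S)k+f^0+\mathcal SF^0+\mathcal Q(F^0+k)\perp\mathcal V .$$
By Lemma B.2, the solution $k\in\mathcal V$ of $(1+\mathcal S)k-f\perp\mathcal V$ satisfies $\|k\|_\infty\le C_\kappa\|f\|_*$, uniformly in $R$ and $\beta$. For $|H|\le H_*$ small, the contraction principle in $\ell^\infty$ therefore gives a solution with $\|F\|_\infty\le C_\kappa|H|$.

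*Step 4: global minimality.* Write $F=\nabla\varphi$ on $\mathbb X$. By Step 1, $\varphi$ is $C_\kappa|H|$-Lipschitz for the Euclidean distance. Extend it to all cells with the same Lipschitz constant, and set $H'=\nabla\varphi$. Then
$$\|H'\|_\infty\le C_\kappa|H|\le H_0,\qquad H'-H\in\ell^2 .$$
Since $\operatorname{curl}^*H'=0$ on $\mathbb Z^3$, the restriction of $H'$ to $\Lambda_2$ has current $-\mathcal CF$.

Square summable gradients are orthogonal to square summable divergence-free fields, as one sees by Fourier transform. Hence $\|B-H\|_2^2-\|B-H'\|_2^2$ is the same for all configurations of finite energy. Therefore
$$\mathcal G_H^{\rm vac}=\mathcal G_{H'}+\frac\kappa2\sum_{p\notin\Lambda_2}(B_p-F_p)^2+\mathrm{const}.$$
By Theorem 4.2, the first term is minimized only by $(a,\Delta^0+r)$, up to gauge. The field $B^F$ is divergence-free, so it has a potential extending $a$. For this potential the second term vanishes. This proves existence and uniqueness. The decay follows from (4.3), because $\mathcal CF$ is supported within distance $2$ of $\mathbb Z^3\setminus\Lambda$. ∎

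### 5.2 At and Above the Critical Temperature

*Proof of Proposition 1.2.* There is now no gap, and clustering comes from the lowest Matsubara frequency alone. We use Proposition 2.2 with $\beta_1=\beta$ and $\eta=\pi/\beta$. All norms are taken over the sample.

The function $\chi_\beta$ is concave, so Klein's inequality holds for nonnegative matrices:
$$\operatorname{Tr}\chi_\beta(X)\le\operatorname{Tr}\chi_\beta(Y)+\operatorname{Tr}\chi_\beta'(Y)(X-Y).$$
Take $X=\mathcal D(A,\Delta)^2$ and $Y=\mathcal D(A,0)^2$. The diagonal blocks of $X-Y$ equal $|\Delta|^2$, and $T(A,0)=\tilde T(A,0)$. For $|\Delta|\le g/2$ we obtain
$$\begin{aligned}\mathcal F(A,\Delta)&\ge\mathcal F(A,0)+\sum_x|\Delta_x|^2\big(g^{-1}-2\chi_\beta'(h_A^2)(x,x)\big)\\&\ge\mathcal F(0,0)-C\|B\|_2^2-C|\partial\Lambda|,\end{aligned}$$
where we used $I(\beta)\le1/g$. The competitor $\Delta=0$, $B=H$ has energy at most $\mathcal F(0,0)+C\|H\|_2^2$. A minimizer thus satisfies
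$$\kappa\|B-H\|_2^2\le C\big(\|B-H\|_2^2+\|H\|_2^2+|\partial\Lambda|\big).$$
For large $\kappa$ this is the claim. ∎

## A Proof of Propositions 2.1 and 2.2

*Proof of Proposition 2.1.* Let $M=4d+g+1$, so that $\|\mathcal D\|\le M$. Put
$$Z=\frac{M^2-\mathcal D^2}{M^2+\omega_0^2},\qquad t_\omega=\frac{M^2+\omega_0^2}{M^2+\omega^2}.$$
On the support of $\mathfrak m$ we have $t_\omega\le1$, and $\mathcal D^2+\omega^2=(M^2+\omega^2)(1-t_\omega Z)$. Expanding the logarithm in (2.2) gives
$$\phi_\beta(\mathcal D)=\phi_\beta(M)-\sum_{n\ge1}\frac{b_n}nZ^n,\qquad0\le b_n=\frac12\int t_\omega^n\,d\mathfrak m\le\frac{M^2+\omega_0^2}{4M}.\tag{A.1}$$
The hypothesis implies $0\le Z\le\vartheta$, where $\vartheta=1-\eta^2/(M^2+\omega_0^2)\le1-c$.

Define $\tau_{x,n}=-n^{-1}b_n\operatorname{tr}_{\mathbb C^2}Z^n(x,x)$. This is a sum over closed walks of length at most $2n$, so it depends only on the variables in $\Lambda(x,n)$. Gauge transformations conjugate $Z$ by a diagonal unitary and leave $\tau_{x,n}$ unchanged.

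The partial derivatives of $Z$ of order at most three are bounded in norm. By Leibniz' rule, those of $Z^n$ are bounded by $Cn^3\vartheta^{\max(n-3,0)}$. This proves the estimate and justifies termwise differentiation.

For $\tilde{\mathcal D}$ the argument is the same. A gauge transformation of $A$ alone conjugates it by $e^{i\theta}$. The substitution $A\mapsto-A$ is complex conjugation, which preserves the real number $\tilde\tau_{x,n}$. ∎

*Proof of Proposition 2.2.* Fix $x$, and choose the gauge in which $A$ vanishes on a spanning tree of shortest paths from $x$. For a bond $b$ of $\Lambda(x,n)$, the value $A_b$ is then the circulation around a closed path through $x$ of length at most $3n$. Definition 2.1 and the Cauchy–Schwarz inequality give
$$\Big(\sum_{b\subset\Lambda(x,n)}|A_b|\Big)^2\le Cn^C\sum_{|p-x|\le3Kn}B_p^2.\tag{A.2}$$

By (2.4), or because $\omega_0\ge\eta$, Proposition 2.1 applies to $\tilde{\mathcal D}(sA,\Delta)$ for all real $s$. The function $s\mapsto\tilde\tau_{x,n}(sA,\Delta)$ is even. Taylor's formula and (A.2) therefore yield
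$$|\tilde\tau_{x,n}(A,\Delta)-\tilde\tau_{x,n}(0,\Delta)|\le Ce^{-cn}\sum_{|p-x|\le3Kn}B_p^2 .$$
The same bound holds for $\partial_{\Delta_y}\tilde\tau_{x,n}$, which vanishes unless $y\in\Lambda(x,n)$. Summing over $y$, $x$ and $n$ proves the first claim.

By (A.1), $\chi_\beta'$ also has a power series in $Z$ with bounded coefficients. The same argument gives
$$\sum_x|\chi_\beta'(h_A^2)(x,x)-\chi_\beta'(h_0^2)(x,x)|\le C\|B\|_2^2 .$$
At $A=0$, the terms with $n<\operatorname{dist}(x,\partial\Lambda)$ coincide with those of the infinite lattice. There the diagonal of $2\chi_\beta'(h_0^2)$ is $I(\beta)$. The remaining terms are $O(e^{-c\operatorname{dist}(x,\partial\Lambda)})$, and their sum over $x$ is at most $C|\partial\Lambda|$. ∎

## B Technical Lemmata

**Lemma B.1.** *Let $\varepsilon=\|u\|_\infty\le\varepsilon_0$ and let $w$ be reduced. Then the remainder (4.6) satisfies $|\mathcal R|\le C\varepsilon(\|w\|_2^2+\|q\|_1)$.*

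*Proof.* Put $\Phi_\nu(w)=E_\nu(u+w)-E_\nu(w)$. Since $E_0'(0)=0$, we have $\mathcal R=\mathcal R_1+\mathcal R_2$, with
$$\mathcal R_1=\Phi_\nu(w)-\Phi_\nu(0)-\Phi_\nu'(0)w,\qquad\mathcal R_2=(\Phi_\nu-\Phi_0)(0)+(\Phi_\nu-\Phi_0)'(0)w .$$
The term $g^{-1}\|\Delta\|_2^2$ contributes to $\Phi_\nu$ an affine function independent of $\nu$, so it drops out of both.

Let $\mathcal D(s,t)$ be the operator that enters $E_\nu(su+tw)$. By (2.4),
$$|\mathcal D(0,0)|\ge\delta,\qquad|\mathcal D(s,0)|\ge3\delta/4\quad(0\le s\le1),$$
for every $\nu$. For $t>0$ the gap may close.

*Estimate of $\mathcal R_1$.* Let $\zeta$ be smooth, equal to $1$ on $[-\delta/4,\delta/4]$ and supported in $(-\delta/2,\delta/2)$. On $[-M,M]$ write $\phi_\beta=\zeta\phi_\beta+\phi^{\rm s}$. We can take $\phi^{\rm s}$ smooth and supported in $[-M-1,M+1]$, with every derivative bounded uniformly in $\beta$.

Apply Fourier inversion, Duhamel's formula and Hölder's inequality to $\Psi(X)=\operatorname{Tr}\phi^{\rm s}(X)$. For $k\le3$ and $\sum_i1/p_i=1$ they give
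$$|\Psi^{(k)}(X)[X_1,\dots,X_k]|\le C\prod_i\|X_i\|_{p_i}.$$
The derivatives of $\mathcal D(s,t)$ obey
$$\|\mathcal D_s\|_\infty\le C\varepsilon,\qquad\|\mathcal D_t\|_2\le C\|w\|_2,\qquad\|\mathcal D_{st}\|_2\le C\varepsilon\|w\|_2,$$
$$\|\mathcal D_{tt}\|_1\le C\|w\|_2^2,\qquad\|\mathcal D_{stt}\|_1\le C\varepsilon\|w\|_2^2 .$$
By the chain rule, $|\partial_s\partial_t^2\Psi(\mathcal D(s,t))|\le C\varepsilon\|w\|_2^2$. Up to sign, the contribution of $\phi^{\rm s}$ to $\mathcal R_1$ is the integral of this derivative against $(1-t)\,ds\,dt$ over $[0,1]^2$. It therefore has the required bound.

Because of the gap at $t=0$, the contribution of $\zeta\phi_\beta$ is, up to sign,
$$\operatorname{Tr}(\zeta\phi_\beta)(\mathcal D(1,1))-\operatorname{Tr}(\zeta\phi_\beta)(\mathcal D(0,1)).$$
The ordered eigenvalues of these two operators differ by at most $(2d+1)\varepsilon\le\delta/4$. So only the eigenvalues of $\mathcal D(0,1)$ in $[-3\delta/4,3\delta/4]$ contribute, each by at most $C\varepsilon$. By (2.1) with $p=2$, their number is at most
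$$16\delta^{-2}\|\mathcal D(0,1)-\mathcal D(0,0)\|_2^2\le C\|w\|_2^2 .$$

*Estimate of $\mathcal R_2$.* Only the gapped operators $\mathcal D(s,0)$ occur, so we expand by Proposition 2.1. Suppose that $q$ vanishes within distance $3Kn$ of $x$. By (A.2), a gauge transformation with values in $\pi\mathbb Z$ removes $\pi\nu$ on $\Lambda(x,n)$, and it does not change $\Delta$. The term $(x,n)$ then cancels in $\Phi_\nu-\Phi_0$.

For each $n$, at most $Cn^d\|q\|_1$ sites $x$ remain. By the derivative bounds, each contributes at most $C\varepsilon(1+\|w\|_\infty)n^{2d}e^{-cn}$. Since $\|w\|_\infty\le C$, summation gives $|\mathcal R_2|\le C\varepsilon\|q\|_1$. ∎

**Lemma B.2.** *In the setting of Section 5.1, every $f\in\ell^2$ determines a unique $k\in\mathcal V$ with $(1+\mathcal S)k-f\perp\mathcal V$. It satisfies $\|k\|_\infty\le C_\kappa\|f\|_*$, uniformly in $R\ge4\ell$ and $\beta\ge\beta_1$.*

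*Proof.* Since $\mathcal S\ge0$, the solution exists, is unique and obeys $\|k\|_2\le\|f\|_2$. In this proof, constants may depend on $\kappa$. For $j\ge1$ put
$$N_j(k)^2=\sup_{z,\ s\ge j}s^{-2}\sum_{|p-z|\le s}k_p^2 .$$
An exponentially decaying kernel acts boundedly for $N_j$, uniformly in $j$. Moreover $\|k\|_\infty\le jN_j(k)$. It thus suffices to find one $j$ for which $N_j(k)\le j\|f\|_*$ always holds.

Suppose there is none. For each $j$ we then have data $R_j,\beta_j,f_j$ with $N_j(k_j)=1$ and $\|f_j\|_*\le1/j$. We also have $z_j$ and $s_j\ge j$ with
$$\sum_{|p-z_j|\le s_j}k_{j,p}^2\ge s_j^2/2.\tag{B.1}$$
As $\|k_j\|_2\le R_j/j$, it follows that $s_j/R_j\to0$.

*Compactness.* Use the variable $y=(z-z_j)/s_j$. The unit ball meets the exterior by (B.1). Along a subsequence, the exterior therefore converges to a set $U$ that is either $\mathbb R^3$ or an open half-space.

Write $k_j=\nabla\varphi_j$. Let $u_j=s_j^{-1/2}\varphi_j$ on the rescaled exterior cells, and $u_j=0$ elsewhere. Normalize $\varphi_j$ so that $u_j$ has mean zero on a fixed ball compactly contained in $U$. The difference quotients of $u_j$ along edges of $\mathbb X$ are $s_j^{1/2}k_j$. Their squared $L^2$ norm on $\{|y|\le\rho\}$ is at most $C\rho^2$ for $\rho\ge1$.

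By the Poincaré and Rellich theorems, applied to multilinear interpolants, a subsequence converges in $L^2_{\rm loc}(U)$ to a function $u$. The difference quotients converge weakly to $1_U\nabla u$, and
$$\int_{U\cap\{|y|\le\rho\}}|\nabla u|^2\le C\rho^2\qquad(\rho\ge1).\tag{B.2}$$

No mass concentrates at $\partial U$. To see this, choose a signed coordinate direction whose scalar product with the unit normal pointing into $U$ is at least $1/2$. By Step 1 of Section 5.1, steps in this direction are edges of $\mathbb X$ on bounded sets of $y$, for large $j$. Apply the one-dimensional Sobolev inequality along these lines. It bounds the integral of $u_j^2$ over the part of $\{|y|\le\rho\}$ within distance $\varepsilon$ of $\partial U$ by $C_\rho(\varepsilon+s_j^{-1})$. Hence $u_j\to1_Uu$ in $L^2_{\rm loc}(\mathbb R^3)$.

*The limit vanishes.* Test the equation with the gradient of $s_j^{1/2}\chi(y)$, where $\chi\in C_c^\infty(\mathbb R^3)$, and divide by $s_j^2$. This gradient has $\ell^2$ norm $O(s_j)$, and its restriction to the surface layer has norm $O(s_j^{1/2})$. So the term with $f_j$ is $O(1/j)$ and the term with $\mathcal S$ is $O(s_j^{-1/2})$. In the limit,
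$$\int_U\nabla u\cdot\nabla\chi=0 .$$
After even reflection, if $U$ is a half-space, $u$ is harmonic on $\mathbb R^3$. The mean value property and (B.2) give $\nabla u=0$. By the normalization, $u=0$.

*Contradiction.* Let $\chi$ be a cutoff equal to $1$ on $\{|y|\le2\}$, and test with $\nabla(\chi^2\varphi_j)$. This equals $\chi^2k_j+e_j$, where $\chi$ is evaluated at one cell of each plaquette and, for a fixed $\rho$,
$$\|e_j\|_2^2\le Cs_j^2\int_{|y|\le\rho}u_j^2=o(s_j^2).$$
Hence $\langle\chi^2k_j,(1+\mathcal S)k_j\rangle=o(s_j^2)$. The commutator $[\chi,\mathcal S]$ has an exponentially decaying kernel of size $O(s_j^{-1})$. Therefore
$$\langle\chi^2k_j,\mathcal Sk_j\rangle=\langle\chi k_j,\mathcal S\chi k_j\rangle+\langle\chi k_j,[\chi,\mathcal S]k_j\rangle\ge-Cs_j .$$
We conclude that $\|\chi k_j\|_2^2=o(s_j^2)$, which contradicts (B.1). ∎
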